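\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\newcommand\Zp{\mathbf{Z}_p}
\newcommand\Qp{\mathbf{Q}_p}
\newcommand\Fp{\mathbf{F}_p}
\newcommand\At{\widetilde{\mathbf{A}}}
\newcommand\Dt{\widetilde{\mathbf{D}}}
\newcommand\Xt{\widetilde{X}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\fs{\mathfrak{s}}
\newcommand\la{\mathrm{la}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\Tr{Tr}

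\title{Locally analytic vectors and $p$-adic Lie towers over affinoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kedlaya has conjectured that locally analytic vectors decomplete the overconvergent $(\varphi,\Gamma)$-modules attached to any infinitely ramified $p$-adic Lie extension of a $p$-adic field. We study this question for an arbitrary $p$-adic Lie tower $\Xt\to X$ over an arbitrary smooth affinoid $X$.

We prove that $\Xt$ is affinoid perfectoid and satisfies the conjecture if and only if its Sen map is injective at every point. The tower need not contain the cyclotomic tower, and the result holds over $X$ itself, without localizing. Under the same condition, the locally analytic vectors are dense in the overconvergent period rings of $\Xt$, and the higher locally analytic vectors vanish. When $X$ is a point, this shows that the degenerate case of Poyeton's dichotomy for $\Zp$-extensions never occurs.
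\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\Qp$. If $K_\infty/K$ is an infinitely ramified $p$-adic Lie extension, every $\Zp$-representation of $\Gal(\overline K/K)$ gives a module over the ring $\At^\dagger_K$ of overconvergent Witt vectors of the tilt of $\widehat K_\infty$. This ring is too large for the Lie algebra of $\Gal(K_\infty/K)$ to act on it. For the cyclotomic extension, the theorem of Cherbonnier and Colmez \cite{CC} descends these modules to a ring of power series. Berger \cite{Ber} recovered this descent by taking locally analytic vectors, and Kedlaya \cite[Conj.~12.13]{Ked} conjectured that locally analytic vectors give a descent for every $K_\infty/K$.

Berger and Rozensztajn \cite{BR} and Porat \cite{Por} have developed a notion of locally analytic vector, based on Mahler expansions, which makes sense when $p$ is not invertible. Porat proved descent and the vanishing of higher locally analytic vectors under the Tate--Sen conditions. These conditions are available when $K_\infty$ contains an unramified twist of the cyclotomic extension. For a totally ramified $\Zp$-extension and $p\ne2$, Poyeton \cite[Thms.~0.1 and 0.2]{Poy} obtained a dichotomy: either $(\At_K^\dagger)^\la=\cO_K$, or $(\At_K^\dagger)^\la$ is, up to Frobenius, a ring of overconvergent series in one variable lifting the field of norms. Theorem 0.3 of \cite{Poy} asserts that the anticyclotomic extension falls in the first case and contradicts Kedlaya's conjecture. Wei \cite{Wei} has since located a gap in that proof and constructed an overconvergent lift for the anticyclotomic extension. As he points out, this does not decide the conjecture in the form considered in \cite{Poy}.

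The same question can be asked over a base of any dimension, where descent is known for toric towers \cite{AB,KL2}. In this paper we answer it for all $p$-adic Lie towers over all smooth affinoids.

From now on $K$ is either a finite extension of $\Qp$ (the \emph{arithmetic case}) or a perfectoid field containing $\Qp(\mu_{p^\infty})$ (the \emph{geometric case}). Let $X$ be a smooth affinoid over $K$, let $G$ be a compact $p$-adic Lie group, and let $\Xt\to X$ be a pro-\'etale $G$-torsor. At a geometric point $x$ of $\Xt$ with values in a field $C$, Sen theory provides a linear map
\[\theta_x:\cT_x\longrightarrow C\otimes_{\Qp}\Lie G,\]
which we call the \emph{Sen map} and define in \S\ref{sec:sen}. In the geometric case, $\cT_x$ is the tangent space of $X$ and $\theta_x$ is the geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. In the arithmetic case, $\cT_x$ has one more dimension, which accounts for Sen's original operator \cite{Sen}; compare \cite{He1} and \cite[\S6.4]{ALRS}.

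Suppose that $\Xt$ is affinoid perfectoid, with ring of functions $\widetilde A$. For $\rho>0$, let $\At^{(0,\rho]}(\widetilde A)$ be the ring of Witt vectors $\sum p^k[x_k]\in W(\widetilde A^\flat)$ such that $v(x_k)+k/\rho\to+\infty$. A $\Zp$-local system $\mathbf L$ on $X$ gives a finite projective module $\Dt^{(0,\rho]}(\mathbf L)=H^0(\Xt,\mathbf L\otimes\At^{(0,\rho]})$ over this ring, with a semilinear action of $G$ \cite[\S8.5]{KL1}. Our main result is the following.

\begin{theo}\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}
\item The Sen map of $\Xt\to X$ is injective at every geometric point.
\item The tower $\Xt$ is affinoid perfectoid, and for every $\Zp$-local system $\mathbf L$ on $X$ and every $\rho>0$ the natural map
\[\At^{(0,\rho]}(\widetilde A)\otimes_{\At^{(0,\rho]}(\widetilde A)^\la}\Dt^{(0,\rho]}(\mathbf L)^\la\longrightarrow\Dt^{(0,\rho]}(\mathbf L)\]
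is an isomorphism.
\end{enumerate}
\end{theo}

There is no assumption on $p$, on $G$, on the reduction of $X$ or on the existence of coordinates on $X$. In the arithmetic case we do not assume that the tower contains a twist of the cyclotomic tower. The implication $(1)\Rightarrow(2)$ is a special case of a statement which needs no Frobenius structure.

\begin{theo}\label{thm:modules}
Assume that the Sen map is injective at every geometric point. Then $\Xt$ is affinoid perfectoid. Let $\Lambda$ be one of the rings $\widetilde A$, $\widetilde A^\flat$, $\At^{(0,\rho]}(\widetilde A)$, and let $M$ be a finite projective $\Lambda$-module with a continuous semilinear action of $G$. Then:
\begin{enumerate}
\item $M^\la$ is dense in $M$;
\item the higher locally analytic vectors $R^i_\la(M)$ vanish for $i\ge1$;
\item $M^\la$ is finite projective over $\Lambda^\la$, and $\Lambda\otimes_{\Lambda^\la}M^\la\to M$ is an isomorphism.
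\end{enumerate}
\end{theo}

The case where $X$ is a point settles Poyeton's dichotomy.

\begin{coro}\label{cor:point}
Let $K$ be a finite extension of $\Qp$ and let $K_\infty/K$ be an infinitely ramified $p$-adic Lie extension. Then Kedlaya's conjecture holds for $K_\infty/K$, in the form (2) of theorem \ref{thm:main}, and every locally analytic vector of $\widehat K_\infty^\flat$ lifts to $(\At_K^\dagger)^\la$. In particular the first case of \cite[Thm.~0.1]{Poy} never occurs.
\end{coro}

Two conventions should be kept in mind. First, locally analytic vectors are taken in the sense of Mahler expansions, as in \cite{Por,Poy}, and we work with the Tate rings $\At^{(0,\rho]}$, whose union is $\At^\dagger$. We claim nothing about their rings of integers, nor about the stricter notion of analyticity for which Wei \cite[\S7.5]{Wei} gives a counterexample. Second, ``affinoid perfectoid'' means that the diamond $\Xt$ is represented by an affinoid perfectoid space.

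In the geometric case, the perfectoidness in theorem \ref{thm:modules} is the version for diamonds of one direction of \cite[Conj.~3.3.5]{RC}. That conjecture was proved over abelian varieties in \cite{BCH}, and He \cite{He2} proved a pointwise form of this direction. Qiu and Yu \cite{QY} have shown, over $\mathbf C_p$, that locally analytic decompletion forces the Sen map to be injective; our implication $(2)\Rightarrow(1)$ is a variant of their result. They also construct an affinoid perfectoid tower whose Sen map is not injective. By theorem \ref{thm:main}, Kedlaya's conjecture fails for that tower, so condition (1) cannot be replaced by perfectoidness.

The proof starts from an observation used in \cite{BR,Por,Poy}: in characteristic $p$, Frobenius rescales the radius of analyticity. It is therefore enough to prove one estimate modulo $p$, for one radius, provided that the loss in this estimate is smaller than the valuation of $p$. Such an estimate can be checked in characteristic $0$, and it only involves a finite abelian quotient of a small subgroup of $G$. Sen theory gives it with a large loss, and we make the loss small by raising approximate eigenvectors to $p$-power exponents. This works when certain minors of the Sen map are invertible on the whole tower. The general case follows by exhibiting the tower as a retract of one which has this property.

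\section*{Structure of the paper}
Section \ref{sec:la} sets up the cohomological estimates and the spaces of locally analytic functions. In section \ref{sec:ts} we show that the Tate--Sen constants of a toric tower stay bounded along a Lie tower. Section \ref{sec:sen} defines the Sen map. The estimate modulo $p$ is proved in section \ref{sec:est}. In section \ref{sec:dec} we deduce from it a decompletion theorem in the presence of a toric chart, and section \ref{sec:end} contains the proofs of the results stated above.

\section*{Notations}
We write $v$ for the spectral valuation of a uniform Banach ring, with $v(p)=1$, and $v(x)=v(x^\sharp)$ on a tilt. The valuation of a matrix, of a polynomial or of a continuous cochain is the minimum of the valuations of its entries, coefficients or values. An additive map $f$ \emph{gains} $c$ if $v(f(x))\ge v(x)+c$ for all $x$, and \emph{loses at most} $c$ if it gains $-c$. All cochains are continuous. We fix a compatible system $\eps$ of primitive $p^n$-th roots of unity, so that $v(\eps-1)=p/(p-1)$, and we use it to identify $\Zp(1)$ with $\Zp$. Rings of integral elements are omitted from the notation $\Spa$.

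\section{Acyclic modules and locally analytic vectors}\label{sec:la}

\subsection{Acyclicity with bounded loss}
Let $\Pi$ be a profinite group. A \emph{valued $\Pi$-module} is a $\Zp$-module $M$, separated and complete for a valuation $v$ for which $p$ gains $1$, with a continuous action of $\Pi$ by isometries. We put $M^{>u}=\{x:v(x)>u\}$, and we call the discrete module $M[u,a]=M^{>u}/M^{>u+a}$ a \emph{window} of width $a$.

\begin{defi}
Let $c\ge0$. We say that $M$ is \emph{$c$-acyclic} if $H^i(\Pi,M^{>u})\to H^i(\Pi,M^{>u-c})$ is zero for all real $u$ and all $i\ge1$.
\end{defi}

A module which is $c$-acyclic for all $c>0$ is $0$-acyclic, because the valuation of a cochain is attained.

\begin{lemm}\label{lem:window}
\begin{enumerate}
\item If $M$ is $c$-acyclic and $x$ is a cochain of degree $i\ge0$ with $v(dx)>u$, there is a cocycle $x'$ with $v(x-x')>u-c$.
\item Let $a>c$. Then $M$ is $c$-acyclic if and only if $H^i(\Pi,M[u,a])\to H^i(\Pi,M[u-c,a])$ is zero for all $u$ and all $i\ge1$.
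\end{enumerate}
\end{lemm}
\begin{proof}
For (1), write $dx=dz$ with $v(z)>u-c$ and take $x'=x-z$.

Suppose that $M$ is $c$-acyclic, and lift a cocycle of $M[u,a]$ to a cochain of $M^{>u}$. By (1), this cochain is congruent modulo $M^{>u+a-c}$ to a cocycle of $M^{>u}$, which is a coboundary in $M^{>u-c}$. Conversely, if the maps in (2) vanish, every cocycle of $M^{>u}$ can be written $dy+x'$ with $v(y)>u-c$ and $v(x')>u+(a-c)$. We conclude by iterating.
\end{proof}

Let $B$ be a perfectoid $\Qp$-algebra. Until \S\ref{sec:end} we assume that $\rho\le1$, and $\Lambda(B)$ denotes one of the rings $B$, $B^\flat$, $\At^{(0,\rho]}(B)$. The last one is complete for the valuation $\min_k(v(x_k)+k/\rho)$.

\begin{lemm}\label{lem:tilt}
For $a\le1$ there are isomorphisms
\[B^\flat[u,a]\simeq B[u,a],\qquad\bigoplus_{k\ge0}B^\flat[u-k/\rho,a]\simeq\At^{(0,\rho]}(B)[u,a],\]
functorial in $B$ and compatible with the maps which decrease $u$.
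\end{lemm}
\begin{proof}
They are given by $x\mapsto x^\sharp$ and $(x_k)\mapsto\sum p^k[x_k]$. They are additive because $[x]+[y]-[x+y]=\sum_{k\ge1}p^k[z_k]$ with $v(z_k)\ge\min(v(x),v(y))$. The second map is then bijective by definition. The first one is injective since $v(x^\sharp)=v(x)$, and it is surjective since $B^{\flat\circ}\to B^\circ/p$ is, as one sees by rescaling.
\end{proof}

We use almost purity \cite{Sch1,KL1} in the following form. If $\Spa B\to\Spa B^\Sigma$ is a torsor of affinoid perfectoid spaces under a profinite group $\Sigma$, then $H^i(\Sigma,B^\circ/p^a)$ is almost zero for $i\ge1$ and almost equal to $(B^\Sigma)^\circ/p^a$ for $i=0$. The module $\Lambda(B)$ is then $0$-acyclic, with invariants $\Lambda(B^\Sigma)$. Moreover, for an open subgroup $\Sigma'$ of $\Sigma$,
\begin{equation}\label{eq:trace}
\Tr:\Lambda(B)^{\Sigma'}\to\Lambda(B)^\Sigma\quad\text{is surjective.}
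\end{equation}
For $B$ and $B^\flat$ this holds because the extension is finite \'etale. For Witt vectors, take $x\in(B^\flat)^{\Sigma'}$ of trace $1$. After replacing $x$ by a $p^j$-th root we have $v(x)>-1$, and then $\Tr[x]$ is a unit.

\subsection{Locally analytic functions}
Let $H$ be a uniform pro-$p$-group \cite{DDMS} with an ordered basis $g_1,\dots,g_d$, and write its elements as $g_1^{x_1}\cdots g_d^{x_d}$. Put $b_i=g_i-1$. The monomials $b^\alpha$, $\alpha\in\N^d$, form a topological basis of $\Zp[\![H]\!]$, dual to the functions $\binom x\alpha$. For $\lambda\in\mathbf R_{>0}^d$, let $\cC_\lambda(H,M)$ be the module of functions $f=\sum m_\alpha\binom x\alpha$ from $H$ to $M$ such that $v(m_\alpha)-\langle\lambda,\alpha\rangle\to+\infty$, with the valuation
\[v_\lambda(f)=\min_\alpha\bigl(v(m_\alpha)-\langle\lambda,\alpha\rangle\bigr).\]
We write $\cC_t$ when all the $\lambda_i$ are equal to some $t<1$. If $M$ is a Banach ring then so is $\cC_\lambda(H,M)$. For $f\in\cC_\lambda(H,M)$ and $0<t\le1$ we have
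\begin{equation}\label{eq:concave}
v_{t\lambda}(f)\ge(1-t)v(f)+t\,v_\lambda(f).
\end{equation}

If $\mathfrak m$ is the maximal ideal of $\Zp[\![H]\!]$, then $\mathfrak m^k$ is the closed span of the $p^jb^\alpha$ with $j+|\alpha|\ge k$, and the graded ring of $\Fp[\![H]\!]$ is the symmetric algebra of $H/H^p$ \cite[Ch.~7]{DDMS}. Hence $\cC_t(H,M)$ is independent of the basis, stable under translations, and contravariant in $H$. If a semidirect product $H\rtimes\Gamma$ acts on $M$, we identify $H$ with $(H\rtimes\Gamma)/\Gamma$ and put $(\sigma f)(x)=\sigma(f(\sigma^{-1}x))$. The invariant functions are the orbit maps of the elements of $M^\Gamma$.

For a valued module $M$ over a compact $p$-adic Lie group $G$, we put, following \cite{Por},
\[R^i_\la(M)=\varinjlim_{H,\,t}H^i(H,\cC_t(H,M)),\qquad M^\la=R^0_\la(M)\subset M,\]
where $H$ runs through the uniform open subgroups of $G$. For a $\Qp$-Banach space, $M^\la$ is the usual space of locally analytic vectors, by Amice's theorem. In a Banach ring, a locally analytic element $x$ with $v(x-1)>0$ has a locally analytic inverse, by \eqref{eq:concave} and the geometric series.

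Unequal weights $\lambda_i$ are allowed on small enough subgroups. Let $\Pi_0=H\rtimes\Gamma$ be a uniform group, with $H$ and $\Gamma$ uniform. Put $\Pi_n=\Pi_0^{p^n}$ and $H_n=H^{p^n}$, and use the basis $(g_i^{p^n})$ of $H_n$. The quotient $\Pi_n/\Pi_{2n}$ is abelian. For $\sigma\in\Pi_n$, let $\ell(\sigma)\in\Zp^d$ be the coordinates of its component in $H_n$.

\begin{lemm}\label{lem:aniso}
Let $\lambda\in\,]0,1]^d$. If $n$ is large enough, the following holds for all $0<t\le1$ and all valued $\Pi_n$-modules $M$.
\begin{enumerate}
\item $\cC_{t\lambda}(H_n,M)$ is a valued $\Pi_n$-module. For $a\le1/2$, the action on its window $\bigoplus_\alpha M[u+t\langle\lambda,\alpha\rangle,a]$ is given by formulas, independent of $M$, which only involve the action on the windows of $M$ of width $a$ and the maps between them.
\item For $t=1$, the action of $\sigma$ differs from $f(x)\mapsto\sigma(f(x-\ell(\sigma)))$ by an operator which gains $1$.
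\end{enumerate}
\end{lemm}
\begin{proof}
Give $p$ the weight $1/2$ and $b_i$ the weight $\lambda_i$. Let $F^u\subset\Zp[\![H_n]\!]$ be the closed span of the words in $p$ and the $b_i$ of weight at least $u$. If $g\in H_{2n}$ then $g-1\in\mathfrak m^{n+1}$, which is contained in $F^3$ for large $n$. So $b_ib_j-b_jb_i$, and $\gamma(b_i)-b_i$ for $\gamma\in\Gamma^{p^n}$, belong to $F^3$. Reordering a word of weight $u$, or applying $\gamma$ to it, therefore changes it by an element of $F^{u+1}$. It follows that $F^u$ is the closed span of the $p^jb^\alpha$ of weight at least $u$.

Write $\sigma^{-1}b^\alpha=\sum_\beta c_{\alpha\beta}b^\beta$, so that the Mahler coefficients of $\sigma f$ are $\sum_\beta c_{\alpha\beta}\sigma(m_\beta)$. We get $\frac12v(c_{\alpha\beta})\ge\langle\lambda,\alpha-\beta\rangle$, hence
\[v(c_{\alpha\beta})-t\langle\lambda,\alpha-\beta\rangle\ge\tfrac12v(c_{\alpha\beta}).\]
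This shows that the action is well defined, isometric and continuous. It also shows that the $c_{\alpha\beta}$ which are divisible by $p$ do not contribute on windows of width at most $1/2$, while the others satisfy $\langle\lambda,\beta\rangle\ge\langle\lambda,\alpha\rangle$. This gives (1). Finally, $\sigma^{-1}b^\alpha$ agrees modulo $F^{\langle\lambda,\alpha\rangle+1}$ with the result of the commutative computation, which gives (2).
\end{proof}

\section{The Tate--Sen conditions along a Lie tower}\label{sec:ts}

An affinoid $U=\Spa A$ of dimension $e$ is \emph{small} if it is given a map $(T_1,\dots,T_e)$ to the torus $\Spa K\langle T_i^{\pm1}\rangle$ which is a composite of rational embeddings and finite \'etale maps. Adjoining $\mu_{p^\infty}$ to $K$ and extracting all $p$-power roots of the $T_i$ gives an affinoid perfectoid space $U_\infty=\Spa A_\infty$ \cite[\S4]{Sch1}. It is a torsor under
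\[\Gamma=\Zp(1)^e\rtimes\Gal(K(\mu_{p^\infty})/K),\]
whose dimension $r$ is $e+1$ in the arithmetic case and $e$ in the geometric case.

For large $m$, let $\Gamma_m$ be the subgroup fixing $\mu_{p^m}$ and the $T_i^{1/p^m}$. It is uniform and $\Gamma_m^p=\Gamma_{m+1}$. It has an ordered basis $\gamma_{1,m},\dots,\gamma_{r,m}$, where $\gamma_{j,m}$ is $p^m$ times the $j$-th basis vector of $\Zp^e$ if $j\le e$, and $\gamma_{e+1,m}$ has cyclotomic character $1+p^m$. The first $s$ of these elements generate a closed normal subgroup $\Gamma_m^{(s)}$. We let $\partial_1,\dots,\partial_r$ be the corresponding basis of $\Lie\Gamma$; it will only matter up to scalars.

\begin{defi}
A \emph{framed tower} is a pro-\'etale torsor $Y\to U$, with $U$ small, under a compact $p$-adic Lie group $\Pi=H\rtimes\Gamma$, together with a $\Gamma$-equivariant identification $Y/H=U_\infty$. It is affinoid perfectoid, and we write $Y=\Spa B$.
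\end{defi}

If $\widetilde U\to U$ is a $G$-torsor, then $\widetilde U\times_UU_\infty$ is a framed tower with $H=G$. Adjoining to a framed tower compatible $p$-power roots of a unit $u\in A^\times$ gives a framed tower with group $(H\times\Zp(1))\rtimes\Gamma$, where $\Gamma$ fixes the new roots. We write $\ell_u$ for the coordinate on the new factor.

To \emph{shrink} a framed tower is to replace $\Pi$ by an open subgroup $H'\rtimes\Gamma_m$. The space $Y$ does not change. The new base $Y/(H'\rtimes\Gamma_m)$ is small over $K(\mu_{p^m})$, with coordinates $T_i^{1/p^m}$.

The next two statements are the Tate--Sen method for toric towers \cite{BC08,AB,KL2}. We include proofs because we need to control the constants.

\begin{prop}\label{prop:toric}
Let $S$ be $A_\infty$ or $A_\infty^\flat$. For large $m$, there are a constant $c$ and a $\Gamma_m$-stable decomposition $S=S_0\oplus Q_1\oplus\dots\oplus Q_r$, with $S_0$ a closed subring, such that:
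\begin{enumerate}
\item the projections lose at most $c$, and $\gamma_{j,m}-1$ has an inverse on $Q_j$ which loses at most $c$;
\item in the arithmetic case, $p^m$ and all $\tau-1$ with $\tau\in\Gamma_m^{(e)}$ gain $c+1$ on $Q_r$;
\item if $S=A_\infty$, then $S_0=S^{\Gamma_m}$, the constant $c$ is independent of $m$, and $v((\gamma_{j,m}-1)x)\ge v((\gamma_{j,m}-1)^2x)-c$ for all $x\in S$ and all $j$;
\item if $S=A_\infty^\flat$, then $\gamma-1$ gains $1$ on $S_0$ for all $\gamma\in\Gamma_m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S=A_\infty$, and suppose first that $U$ is the torus. For $j\le e$, let $Q_j$ be the closed span of the $T^\alpha$ for which $j$ is the first index with $p^m\alpha_j\notin\Z$. Let $Q_{e+1}$ consist of the series in the $T_i^{\pm1/p^m}$ whose coefficients are killed by Tate's normalized trace to $K(\mu_{p^m})$. The assertions follow from Tate's estimates \cite[Prop.~4.1.1]{BC08} and from $v(\zeta-1)\le1$ for $\zeta\in\mu_{p^\infty}\smallsetminus\{1\}$. In general, $A_\infty$ is obtained from the case of the torus by completed base change, and the tensor product valuation differs from $v$ by a bounded amount because $A_\infty$ is uniform. All the operators involved are linear over $K\langle T_i^{\pm1}\rangle$, so the estimates carry over.

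Now let $S=A_\infty^\flat$. Put $t_i=T_i^\flat$, and $t_{e+1}=\eps$ in the arithmetic case. Let $F$ be $K^\flat$ or the field of norms of $K(\mu_{p^\infty})/K$. Rational subsets and finite \'etale covers are unchanged by tilting and by completed perfection. So $S$ is the completed perfection of a $\Gamma$-stable affinoid algebra $E$, \'etale over $F\langle t_1^{\pm1},\dots,t_e^{\pm1}\rangle$, and $t_1,\dots,t_r$ is a $p$-basis of $E$. There is thus a constant $c_0$ such that each $a\in E$ is uniquely $\sum_{0\le\beta_i<p}a_\beta^pt^\beta$, with $pv(a_\beta)\ge v(a)-c_0$. Applying $\varphi^{-1}$ repeatedly gives
\[S=\widehat{\bigoplus}\,Et^\alpha,\qquad\alpha\in(\Z[1/p]\cap[0,1[)^r,\]
with projections losing at most $2c_0$. Let $S_0=E$, and let $Q_j$ be the part of this sum where $j$ is the first index with $\alpha_j\ne0$.

Let $\delta(\gamma)$ be the largest amount that $\gamma-1$ gains on $E$. It tends to $+\infty$ as $\gamma\to1$, since $E$ is topologically of finite type. The expansion of $a$ above shows that $\delta(\gamma)\ge\min(p\delta(\gamma),\min_iv(\gamma t_i-t_i))-c_0$. Hence $\delta(\gamma)\ge p^{m+1}/(p-1)-c_0$ for $\gamma\in\Gamma_m$ and $m$ large. This gives (4). It also shows that $\tau-1$ gains $p^{m+1}/(p-1)-3c_0$ on $E'=\widehat{\sum}E\eps^\alpha$ when $\tau\in\Gamma_m^{(e)}$.

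For $j\le e$, the element $\gamma_{j,m}$ multiplies $t^\alpha$ by $\eps^{p^m\alpha_j}$, and $v(\eps^{p^m\alpha_j}-1)\le p^m/(p-1)$ if $\alpha_j\ne0$. For large $m$, a geometric series therefore inverts $\gamma_{j,m}-1$ on $E't^\alpha$ with a loss of at most $p^m/(p-1)$. If $j=e+1$ and $\alpha_j$ has denominator $p^k$, the same argument applies to $\gamma_{j,m}^{p^{k-1}}-1$ on $E\eps^{\alpha_j}$, and this operator is divisible by $\gamma_{j,m}-1$. So (1) and (2) hold with $c=p^m/(p-1)+4c_0$.
\end{proof}

\begin{lemm}\label{lem:descent}
Keep these notations. If $C:\Gamma_m\to\GL_k(S)$ is a cocycle with $v(C-1)>16c$, there is a matrix $P$ with $v(P-1)\ge v(C-1)-4c$ such that $P^{-1}C_\gamma\gamma(P)\in\GL_k(S_0)$ for all $\gamma$. The same holds for cocycles of $H$ with values in $\GL_k(B)$ or $\GL_k(B^\flat)$, with any $c>0$ and with the conclusion $P^{-1}C_gg(P)=1$.
\end{lemm}
\begin{proof}
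Put $Q=\bigoplus Q_j$. We first show that for every cochain $f:\Gamma_m\to Q$ there is $y\in Q$ with
\begin{equation}\label{eq:approx}
v(y)\ge v(f)-2c,\qquad v(f-dy)\ge v(df)-2c.
\end{equation}
At the cost of $c$, we may assume that $f$ has values in $Q_j$. Put $\gamma=\gamma_{j,m}$ and $y=(\gamma-1)^{-1}f(\gamma)$. Then $f'=f-dy$ is a cocycle modulo elements of valuation at least $v(df)$, and $f'(\gamma)=0$. If $j\le e$, the closed subgroup generated by $\gamma$ is normal, so $(\gamma-1)f'\equiv0$ and we are done. If $j=e+1$ and $\tau\in\Gamma_m^{(e)}$, the relation $\gamma\tau=\tau^{1+p^m}\gamma$ gives $(\gamma-1)f'(\tau)\equiv(\tau+\dots+\tau^{p^m})f'(\tau)$. The operator on the right gains $c+1$, so that $v(f'(\tau))\ge v(df)-c$. This proves \eqref{eq:approx}.

Write $C=1+C_0+C_1$ according to $S=S_0\oplus Q$, and put $a=v(C-1)$ and $b=v(C_1)\ge a-c$. The cocycle relation gives $v(dC_1)\ge b+a-2c$. Apply \eqref{eq:approx} to the entries of $C_1$, and replace $C_\gamma$ by $(1-y)^{-1}C_\gamma\gamma(1-y)$. The new $b$ is at least $b+a-6c$, and the new $a$ is at least $\min(a,b-2c)$. The process therefore converges, to a matrix $P$ as required. For $H$ we take $S_0=0$, and \eqref{eq:approx} follows from almost purity.
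\end{proof}

The constants in this lemma do not depend on $k$. This allows us to treat all the levels of the tower at once. From now on $H$ is assumed to be uniform, of dimension $d$.

\begin{prop}\label{prop:uniform}
There are constants $n_1$ and $c$ with the following property. Let $n\ge0$, $m\ge n+n_1$ and $\gamma=\gamma_{j,m}$. Then $B^{H_n}=\ker(\gamma-1)\oplus Q$, where $Q$ is stable under $\gamma$, the projections lose at most $c$, and $\gamma-1$ has an inverse on $Q$ which loses at most $c$.
\end{prop}
\begin{proof}
\emph{Step 1: a basis in characteristic $p$.} Fix $m_0$ such that proposition \ref{prop:toric} holds for $A_\infty^\flat$ and $\Gamma_{m_0}$, and such that $\Gamma_{m_0}$ acts trivially on $H/H_1$. Fix $\varpi=(\eps-1)^{p^i}$ with $i$ large. The space $V$ of functions $H/H_n\to\Fp$ has the basis $\binom x\alpha$, $0\le\alpha_i<p^n$, and $H\rtimes\Gamma_{m_0}$ changes $\binom x\alpha$ by terms of smaller total degree. So its action on the basis $\varpi^{|\alpha|}\binom x\alpha$ of $V\otimes B^\flat$ is trivial modulo $\varpi$.

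Apply lemma \ref{lem:descent} to $H$ and then to $\Gamma_{m_0}$. Evaluation at $1$ identifies $(V\otimes B^\flat)^H$, with its sup valuation, with $(B^\flat)^{H_n}$. We obtain a basis $(f_\alpha)$ of $(B^\flat)^{H_n}$ over $A_\infty^\flat$ such that
\[\min v(a_\alpha)\le v\Bigl(\sum a_\alpha f_\alpha\Bigr)\le\min v(a_\alpha)+dp^nv(\varpi),\]
and such that, for $\sigma\in\Gamma_{m_0}$, the operator $\sigma-1$ preserves $\bigoplus S_0f_\alpha$ and gains $1$ on the coordinates. Since $\sigma^{p^l}-1=(\sigma-1)^{p^l}$, we get $v(\sigma f_\alpha-f_\alpha)\ge p^l$ for $\sigma\in\Gamma_{m_0+l}$.

\emph{Step 2: a basis in characteristic $0$.} Let $k$ be minimal with $p^k\ge2dp^nv(\varpi)$, so that $k-n$ is constant. Put $e_\alpha=(f_\alpha^{1/p^k})^\sharp$. The $f_\alpha^{1/p^k}$ form a basis which satisfies the above inequalities with $1/2$ in place of $dp^nv(\varpi)$. By lemma \ref{lem:tilt} and successive approximation, the $e_\alpha$ form a basis of $B^{H_n}$ over $A_\infty$ with the same property. If $\sigma\in\Gamma_{m_0+k+N}$, then $(f_\alpha^{1/p^{k+N}})^\sharp$ is fixed by $\sigma$ modulo $p$, so $v(\sigma e_\alpha-e_\alpha)\ge N+1$.

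Let $c=c'+2$, where $c'$ is the constant of proposition \ref{prop:toric}(3). Choose an integer $N\ge2c+1$ and $n_1=m_0+k-n+N$. Then $D=\gamma-1$ differs from the operator which applies $\gamma-1$ to the coordinates by an operator which gains $N$. Hence
\begin{equation}\label{eq:cone}
v(Dx)\ge\min\bigl(v(D^2x)-c,\ v(x)+c+1\bigr)\quad\text{for all }x\in B^{H_n}.
\end{equation}

\emph{Step 3: conclusion.} Let $x\ne0$ have a finite orbit under $\gamma$, with average $R(x)=0$. The operator $D$ is invertible on $\Qp[\gamma]x$, with eigenvalues of valuation at most $1$. So the sequence $a_i=v(D^{-i}x)$ satisfies $a_i\ge-i-O(1)$. By \eqref{eq:cone} we have $a_i\ge\min(a_{i-1}-c,a_{i+1}+c+1)$. If $a_1<a_0-c$, it follows by induction that $a_{i+1}<a_i-c$ for all $i$, which is impossible as $c\ge2$. Thus $v(D^{-1}x)\ge v(x)-c$.

For any $x$ with finite orbit we have $x-R(x)=D^{-1}(Dx)$, so $R$ also loses at most $c$. Such vectors are dense, and we take for $Q$ the kernel of the continuous extension of $R$.
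\end{proof}

We increase $n_1$ so that $n_1\ge2$ and $H\rtimes\Gamma_{n_1}$ is uniform, and we put
\[\Pi_n=H_n\rtimes\Gamma_{n+n_1},\qquad\Pi_n^{(s)}=H_n\rtimes\Gamma_{n+n_1}^{(s)},\qquad B_{n,s}=B^{\Pi_n^{(s)}}.\]
Let $\ell_1,\dots,\ell_d,\kappa_1,\dots,\kappa_r$ be the coordinates on $\Pi_n$ for the basis formed by the $g_i^{p^n}$ and the $\gamma_{j,n_1}^{p^n}$. They are homomorphisms modulo $p^{n+1}$. In particular their cup squares vanish modulo $p^n$, even for $p=2$.

\begin{coro}\label{cor:kappa}
There is a constant $c$ such that, for all $n$, all $0\le s\le r$ and all integers $a\le n$, the kernel and the cokernel of the cup product map
\[(B_{n,s}^\circ/p^a)\otimes\textstyle\bigwedge^*(\kappa_1,\dots,\kappa_s)\longrightarrow H^*(\Pi_n^{(s)},B^\circ/p^a)\]
are killed by $p^c$.
\end{coro}
\begin{proof}
For $s=0$ this is almost purity. Let $s\ge1$ and $\gamma=\gamma_{s,n+n_1}$. On a vector with open stabilizer, $R$ and $(\gamma-1)^{-1}(1-R)$ act as polynomials in $\gamma$. By induction such vectors are dense in $B_{n,s-1}$, so both operators preserve $B_{n,s-1}$, and such vectors are dense in $B_{n,s}=R(B_{n,s-1})$. By proposition \ref{prop:uniform}, the kernel and the cokernel of $\gamma-1$ on $B_{n,s-1}^\circ/p^a$ are then equal to $B_{n,s}^\circ/p^a$ up to uniformly bounded torsion. We conclude by the Hochschild--Serre sequence for $\Pi_n^{(s)}/\Pi_n^{(s-1)}\simeq\Zp$.
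\end{proof}

\section{The Sen map}\label{sec:sen}

We characterize the Sen map by the fact that it kills locally analytic vectors, which is due to Berger and Colmez \cite{BC16}, Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. For a framed tower and a geometric point $\xi:B\to C$, put
\[\fs_\xi=\{\partial\in C\otimes\Lie\Pi:(\partial f)(\xi)=0\text{ for all }f\in B^\la\}.\]

\begin{prop}\label{prop:sen}
\begin{enumerate}
\item There is a $B$-linear map $\theta:B\otimes\Lie\Gamma\to B\otimes\Lie H$ such that $\fs_\xi=\{\partial+\theta_\xi(\partial):\partial\in C\otimes\Lie\Gamma\}$ for every $\xi$.
\item Suppose that $H$ is uniform and write $\theta(\partial_j)=\sum_i\theta_{ij}\log g_i$. If $\det(\theta_{ij})_{i,j\le s}\in B^\times$ for $1\le s\le r$, then corollary \ref{cor:kappa} holds for large $n$ with $\ell_1,\dots,\ell_s$ in place of $\kappa_1,\dots,\kappa_s$.
\end{enumerate}
\end{prop}
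\begin{proof}
We may assume that $H$ is uniform, and we normalize $\partial_j=\log\gamma_{j,n_1}$ and $X_i=\log g_i$. By Ado's theorem, an open subgroup of $\Pi$ embeds in some $\GL_k(\Zp)$. Apply lemma \ref{lem:descent} to a shrinking of the tower, first for its group $H$ and then for $\Gamma_m$ with $m$ large. We get $P\in\GL_k(B)$ such that $\sigma(P)=\sigma^{-1}PC_\sigma$ for $\sigma$ near $1$, where $C$ is a continuous homomorphism which is trivial on $H$ near $1$. Thus $P$ is locally analytic, and $X(P)=-XP$ for $X\in\Lie H$. In particular $\fs_\xi\cap(C\otimes\Lie H)=0$. Put $\theta(\partial_j)=\partial_j(P)P^{-1}$.

Let $f\in B^\la$. After multiplying $f$ by a power of $p$, we have, for large $n$ and $\sigma\in\Pi_n$,
\[\sigma(f)-f\equiv p^n\omega_f(\sigma)\bmod p^{2n},\qquad\text{where }\omega_f=\sum_iX_i(f)\ell_i+\sum_j\partial_j(f)\kappa_j.\]
Call a $B^\la$-linear combination of the $\ell_i$ and $\kappa_j$ \emph{negligible} if its product with some fixed power of $p$ is a coboundary of $\Pi_n$ in $B^\circ/p^n$ for all large $n$. The negligible combinations form a $B^\la$-module. By corollary \ref{cor:kappa} in degree $0$, there is $f_n\in B^{\Pi_n}$ with $p^cf\equiv f_n\bmod p^n$. The coboundary of $(p^cf-f_n)/p^n$ is $p^c\omega_f$ modulo $p^n$, so $\omega_f$ is negligible. By the same corollary in degree $1$, a negligible combination of the $\kappa_j$ alone is zero.

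In particular $\omega_PP^{-1}=\sum_j\theta(\partial_j)\kappa_j-\sum_iX_i\ell_i$ is negligible. Applying the linear forms which vanish on $\Lie H$ shows that $\theta(\partial_j)\in B\otimes\Lie H$. It follows that $\ell_i-\sum_j\theta_{ij}\kappa_j$ is negligible for all $i$. Substituting this in $\omega_f$ shows that $\partial_j+\theta(\partial_j)$ kills $f$, which proves (1).

For (2), approximate the $\theta_{ij}$ by $\Pi_n$-invariant elements as above. On $\Pi_n^{(s)}$ we have $\kappa_j=0$ for $j>s$. So, up to a fixed power of $p$, the classes $\ell_1,\dots,\ell_s$ are obtained from $\kappa_1,\dots,\kappa_s$ by an invariant matrix whose inverse is bounded independently of $n$.
\end{proof}

An equivariant map of framed towers sends $\fs_\xi$ into the corresponding subspace, since it pulls back locally analytic vectors to locally analytic vectors. Let $x$ be a geometric point of a smooth space $X$. If $Y_1$ and $Y_2$ are pointed framed towers over small neighborhoods of $x$, their fiber product over a common rational neighborhood is framed with respect to either chart. By proposition \ref{prop:sen}, its space $\fs$ maps isomorphically onto those of $Y_1$ and $Y_2$. All these spaces are thus identified with a single space $\cT_x$ of dimension $r$.

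\begin{defi}
The \emph{Sen map} of a pointed $G$-torsor $\Xt\to X$ is the projection $\cT_x\to C\otimes\Lie G$ given by the framed tower $\Xt\times_XU_\infty$.
\end{defi}

It is functorial in $X$ and in the torsor. The formula $\theta(\partial)=\partial(P)P^{-1}$ shows that it is the usual Sen operator.

\begin{lemm}\label{lem:kummer}
Let $u\in A^\times$. In the framed tower obtained by adjoining the roots of $u$, we have $\ell_u(\theta(\partial_j))=u^{-1}T_j\,\partial u/\partial T_j$ for $j\le e$, where $(\partial_j)$ is the standard basis of $\Lie\Zp^e$. Hence the kernel in $\cT_x$ of the Sen map of the cyclotomic tower is the tangent space, and on it the Sen map of the Kummer tower of $u$ is $d\log u$.
\end{lemm}
\begin{proof}
By functoriality we may assume that $K$ is algebraically closed. By \cite[Lem.~3.24]{Sch2}, the Kummer class of $u$ in $H^1(U,\widehat\cO)$ is the image of $d\log u$ under an $A$-linear map. So the cocycle $\ell_u-\sum_j(u^{-1}T_j\,\partial u/\partial T_j)\ell_{T_j}$ is the coboundary of some $f\in B$, where the $\ell_{T_j}$ are the coordinates of $\Gamma$. This $f$ is locally analytic, and the formula expresses that $\partial_j+\theta(\partial_j)$ kills it.
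\end{proof}

\begin{defi}
A framed tower is \emph{triangular} if there are linear forms $\ell_1,\dots,\ell_r$ on $\Lie H$ such that all the leading principal minors of the matrix $(\ell_i(\theta(\partial_j)))$ are units of $B$.
\end{defi}

Such forms are linearly independent. Complete them to a basis, and exponentiate $p^k$ times the dual lattice for large $k$. This shows that, after shrinking, a triangular tower satisfies the hypothesis of proposition \ref{prop:sen}(2).

\section{An estimate modulo $p$}\label{sec:est}

In this section we assume that $r\ge1$ and that the hypothesis of proposition \ref{prop:sen}(2) holds. Let $w$ be a large integer, and put
\[w_s=3^{r-s}w,\qquad\lambda_s=(p+1)p^{-w_s},\qquad N=24(d+r)w_1,\qquad k=N+w_1.\]
Let $n\ge(r+1)k$. We fix an integer $c$, independent of $w$ and $n$, such that proposition \ref{prop:sen}(2) holds with the constant $c-1$. Let $\cO$ be the ring of integers of $K(\mu_{p^{n+1}})$. It is fixed by $\Pi_n$, and for $a\in p^{-n}\N$ we write $p^a$ for an element of $\cO$ of valuation $a$. All exponents below are of this form, and tensor products are over $\cO$.

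For $1\le s\le r$, consider the free $\cO$-modules
\[L_s=\cO[Z^{\pm1}],\qquad L_s^+=\cO[Z],\qquad C_s=L_s/L_s^+,\]
and let $\tau_s$ be multiplication by $1+p^{\lambda_s}Z$. The map $Z^{-i-1}\mapsto(p^{\lambda_s})^i\binom xi$ identifies $C_s$ with a module of polynomial functions on $\Zp$, on which $\tau_s$ is translation by $1$.

The coefficient of $Z^i$ in $\tau_s^{p^j}-1$ has valuation $j-v(i)+\lambda_si$. For $j\ge w_s$ this is minimal at $i=p^{w_s-1}$ only. Therefore, modulo any power of $p$,
\begin{equation}\label{eq:nu}
\tau_s^{p^j}-1=p^\nu\cdot(\text{unit of }L_s),\qquad j-w_s\le\nu\le j-w_s+3.
\end{equation}
In particular $\tau_s^{p^k}\equiv1\bmod p^N$, and we let $\sigma\in\Pi_n$ act on the reductions of these modules modulo $p^N$ through $\tau_s^{-\ell_s(\sigma)}$. Put
\[F_s=C_1\otimes\dots\otimes C_{s-1}\otimes L_s\otimes B^\circ.\]
We first bound the cohomology of $F_s$ with a large loss.

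\begin{lemm}\label{lem:crude}
For large $w$, the groups $H^i(\Pi_n^{(s)},F_s/p^N)$, $i\ge0$, are killed by $p^{N-1}$.
\end{lemm}
\begin{proof}
Write $F_s=V\otimes B^\circ$. Put $j=5w_1$, $a=4w_1$, $\Pi'=\Pi_{n+j}^{(s)}$ and $\delta_i=\tau_i^{p^j}-1$. Each $\delta_i$ is divisible by $p^a$. So $\Pi'$ acts on $V/p^{2a}$ by $1-\sum_{i\le s}\ell'_i\delta_i$, where the $\ell_i'$ are the coordinates of $\Pi'$. The connecting map $\beta$ of the sequence $0\to F_s/p^a\to F_s/p^{2a}\to F_s/p^a\to0$ is thus, up to sign, the endomorphism $\sum(\delta_i/p^a)\otimes(\ell_i'\cup\cdot)$ of $V\otimes H^*(\Pi',B^\circ/p^a)$.

By proposition \ref{prop:sen}(2), the Koszul complex of the $\delta_i/p^a$ on $V\otimes B_{n+j,s}^\circ/p^a$ maps to the complex defined by $\beta$, with kernel and cokernel killed by $p^c$. The cohomology of the Koszul complex is killed by $\delta_s/p^a$, hence by $p^{j-a}$, by \eqref{eq:nu}. So $p^{j-a+2c}\ker\beta\subset\operatorname{im}\beta$, and $H^*(\Pi',F_s/p^{2a})$ is killed by $p^{j+2c}$. For large $w$, it follows that $H^*(\Pi',F_s/p^{8w_1})$ is killed by $p^{6w_1}$.

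By d\'evissage, $H^*(\Pi',F_s/p^N)$ is killed by $p^{18(d+r)w_1}$. The index of $\Pi'$ in $\Pi_n^{(s)}$ is at most $p^{5(d+r)w_1}$, and we conclude by corestriction.
\end{proof}

We next bound $H^0$ with a small loss. Let $\Delta_0=\Pi_n^{(s)}$. Let $\Delta_1$ be the kernel of $(\ell_1,\dots,\ell_{s-1})$ modulo $p^k$ in $\Delta_0$, and let $\Delta_2$ be the kernel of $(\ell_1,\dots,\ell_s)$ modulo $p^k$. Let $\Sigma\subset\Pi_{2n}$ be an open normal subgroup of $\Pi$, and let $A_\Sigma$ be the finite \'etale $A$-algebra of functions on $Y/\Sigma$.

\begin{lemm}\label{lem:trace}
Let $\xi$ be a Berkovich point of $A_\Sigma$ above a point $\xi_0$ of the Shilov boundary of $A$, and let $L$ be its completed residue field. Let $D_i$ be the stabilizer of $\xi$ in the image of $\Delta_i$ in $\Pi/\Sigma$. Then $[D_1:D_2]\ge p^{k-c}$, and the normalized trace $R:L^{D_2}\to L^{D_1}$ loses at most $c$.
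\end{lemm}
\begin{proof}
The class $\omega=\ell_1\cup\dots\cup\ell_s$ vanishes in $H^s(\Delta_2,\Z/p^{sk})$. For $b\in(B^\circ)^{\Delta_2}$, the projection formula gives $\Tr_{\Delta_0/\Delta_2}(b)\,\omega=0$ in $H^s(\Delta_0,B^\circ/p^{sk})$. By proposition \ref{prop:sen}(2) and rescaling by powers of $p$, the map $\Tr_{\Delta_0/\Delta_2}$ gains $sk-c$ on $B^{\Delta_2}$.

We localize this estimate. The Shilov boundary of $A$ is finite \cite[\S2.4]{Berk}. So for each small neighborhood of $\xi_0$ there is $q\in A$ whose absolute value is maximal at $\xi_0$ and strictly smaller outside this neighborhood. Apply the estimate to $q^ib$, let $i\to\infty$, and shrink the neighborhood. As the trace is $A$-linear, we find that it gains $sk-c$ on the fiber of $A_\Sigma^{\Delta_2}$ at $\xi_0$. An element of $L^{D_2}$ extends to an element of this fiber supported on $\Delta_2\xi$. Hence $\Tr_{D_0/D_2}$ gains $sk-c$ on $L^{D_2}$.

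Taking the trace of $1$ gives $[D_0:D_2]\ge p^{sk-c}$. Since $[D_0:D_1]\le p^{(s-1)k}$, this proves the first claim. If $b\in L^{D_2}$ and $R(b)\ne0$, then $\Tr_{D_0/D_2}(b/R(b))=[D_0:D_2]$, which has valuation at most $sk$. So $v(b/R(b))\le c$.
\end{proof}

\begin{lemm}\label{lem:H0}
Let $\eta=p^{2c+6-w_s}$. For large $w$ and all $a\le N$, the group $H^0(\Pi_n^{(s)},F_s/p^a)$ is killed by $p^\eta$.
\end{lemm}
\begin{proof}
The group $\Delta_1$ acts trivially on $C_i/p^N$ for $i<s$. So it is enough to consider $f\in B^\circ[Z^{\pm1}]$ such that $\tau_s^{-\ell_s(\sigma)}\sigma(f)\equiv f\bmod p^a$ for $\sigma\in\Delta_1$, where $\sigma$ acts on the coefficients, and to show that $v(f)\ge a-\eta$. Suppose that $v(f)<a-\eta$.

We may assume that $f$ has coefficients in some $A_\Sigma$. The spectral valuation of $A_\Sigma$ is attained above the Shilov boundary of $A$. So there is a point $\xi$ as in lemma \ref{lem:trace} at which the Gauss valuation of $f$ is less than $a-\eta$. From now on $v$ denotes this Gauss valuation on the field $L(Z)$.

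For $\sigma\in D_1$, let $l_\sigma\in[0,p^k[$ represent $-\ell_s(\sigma)$. Then $v(\tau_s^{l_\sigma}\sigma(f)/f-1)\ge\eta$. Put $j=w_s+c+3$, $\Phi=f^{p^j}$ and $\mu_\sigma=\tau_s^{p^jl_\sigma}$. Using $v(z^p-1)\ge\min(pv(z-1),v(z-1)+1)$ repeatedly, we get
\begin{equation}\label{eq:power}
v(\mu_\sigma\sigma(\Phi)-\Phi)\ge v(\Phi)+3c+9.
\end{equation}
By \eqref{eq:nu} we have $v(\mu_\sigma-1)\ge c+3$ on $D_1$, and $\mu_\sigma=1$ on $D_2$.

Ax's lemma \cite{Ax} states that, if a finite group $D$ acts on $L$ by isometries and $v(\sigma z-z)\ge u$ for all $\sigma\in D$, there is $z'\in L^D$ with $v(z-z')\ge u-p/(p-1)^2\ge u-2$. It gives $\Phi_i\in L^{D_i}[Z^{\pm1}]$ with
\[v(\Phi-\Phi_1)\ge v(\Phi)+c+1,\qquad v(\Phi-\Phi_2)\ge v(\Phi)+3c+7.\]
Since $R$ fixes $\Phi_1$ and loses at most $c$, we have $v(R\Phi_2-\Phi_1)\ge v(\Phi)+1$, and so $v(R\Phi_2)=v(\Phi)$. Now replace $\Phi$ by $\Phi_2$ in \eqref{eq:power} and apply $R$. We find
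\[v((\mu_\sigma-1)R\Phi_2)\ge v(\Phi)+2c+7,\]
that is, $v(\mu_\sigma-1)\ge2c+7$ for all $\sigma\in D_1$. But lemma \ref{lem:trace} provides $\sigma\in D_1$ with $l_\sigma=p^c$, and then $v(\mu_\sigma-1)\le2c+6$ by \eqref{eq:nu}. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:estimate}
Put $\epsilon_s=p^{2c+9-w_s}$. For large $w$, for $0\le s\le r$, $a\le1$ and $i\ge1$, the group $H^i(\Pi_n^{(s)},C_1\otimes\dots\otimes C_s\otimes B^\circ/p^a)$ is killed by $p^{\epsilon_s}$.
\end{prop}
\begin{proof}
For $s=0$ this is almost purity. Assume the statement for $s-1$. Let $F_s^+\subset F_s$ be the submodule obtained by using $L_s^+$ in place of $L_s$, and let $F$ be $F_s$ or $F_s^+$. Put $\delta=p^{-w_s}$.

The action on $L_s$ is trivial modulo $p^\delta$. So for $b\le N$, the module $F/p^b$ has a filtration with at most $N/\delta$ steps, each a direct sum of modules covered by the induction hypothesis. For large $w$ we have $N\epsilon_{s-1}/\delta=Np^{2c+9}\delta^2\le\delta$. Hence $p^\delta$ kills $H^i(\Pi_n^{(s-1)},F/p^b)$ for $i\ge1$. As $\Pi_n^{(s)}/\Pi_n^{(s-1)}\simeq\Zp$, we deduce that
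\begin{equation}\label{eq:H2}
p^{2\delta}H^i(\Pi_n^{(s)},F/p^b)=0\quad\text{for }i\ge2\text{ and }b\le N.
\end{equation}

Let $x\in H^1(\Pi_n^{(s)},F_s/p^a)$. By \eqref{eq:H2}, $p^{2\delta}x$ lifts to a class $y$ with coefficients in $F_s/p^N$. Let $y'$ be the image of $y$ with coefficients in $F_s/p$. The map $p^{N-1}:F_s/p\to F_s/p^N$ sends $y'$ to $p^{N-1}y$, which is zero by lemma \ref{lem:crude}. So $y'$ comes from $H^0(\Pi_n^{(s)},F_s/p^{N-1})$, and $p^\eta y'=0$ by lemma \ref{lem:H0}. Therefore $p^{2\delta+\eta}x=0$.

Finally $F_s/F_s^+=C_1\otimes\dots\otimes C_s\otimes B^\circ$. The long exact sequence and \eqref{eq:H2} show that the groups in the statement are killed by $p^{4\delta+\eta}$, and $4\delta+\eta\le\epsilon_s$.
\end{proof}

\section{Decompletion for framed towers}\label{sec:dec}

\begin{defi}\label{def:good}
A framed tower is \emph{good} if the following conditions hold, for each of the rings $\Lambda(B)$ and each finite projective $\Lambda(B)$-module $M$ with a continuous semilinear action of $\Pi$.
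\begin{enumerate}
\item[(a)] For every open subgroup $\Gamma'$ of $\Gamma$, the ring $B^{\Gamma'}$ is perfectoid and $Y/\Gamma'=\Spa B^{\Gamma'}$.
\item[(b)] For every such $\Gamma'$, the vectors which are locally analytic for $H$ are dense in $M^{\Gamma'}$.
\item[(c)] For $i\ge1$ we have $\varinjlim H^i(H'\rtimes\Gamma',\cC_t(H',M))=0$, where the limit is over $t$ and over the open subgroups $H'\rtimes\Gamma'$ of $\Pi$ with $H'$ uniform.
\end{enumerate}
\end{defi}

Here $M$ is given a valuation by an embedding as a direct summand of a free module, which we make invariant by taking its infimum over $\Pi$.

\begin{lemm}\label{lem:shrink}
Condition (a) holds as soon as one of the rings $B^{\Gamma'}$ is perfectoid. In that case, condition (b) holds as soon as it holds for arbitrarily small $\Gamma'$. In particular, a framed tower which has a good shrinking is good.
\end{lemm}
\begin{proof}
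Let $\Gamma''$ be open and normal in $\Gamma'$. By Galois descent, $B^{\Gamma''}$ is obtained from $B^{\Gamma'}$ by base change along the finite \'etale cover $U_\infty/\Gamma''\to U_\infty/\Gamma'$. So it is perfectoid if $B^{\Gamma'}$ is. The converse holds because the invariants of a perfectoid ring under a finite group are perfectoid \cite[Thm.~3.3.25]{KL2}. The union of the $B^{\Gamma''}$ is dense in $B$, so $Y\to\Spa B^{\Gamma'}$ is then the pullback of the torsor $U_\infty\to U_\infty/\Gamma'$. This gives (a). The trace $M^{\Gamma''}\to M^{\Gamma'}$ is continuous, preserves local analyticity for $H$, and is surjective by \eqref{eq:trace}. This gives the assertion about (b).
\end{proof}

\begin{prop}\label{prop:triangular}
A triangular framed tower with $r\ge1$ is good.
\end{prop}
\begin{proof}
After shrinking, we are in the setting of \S\ref{sec:est}. Fix $w$ large, with $\epsilon_r\le1/8$, and let $\lambda=(\lambda_1,\dots,\lambda_r,1,\dots,1)\in\,]0,1]^d$. Let $n$ be large and put $\Gamma'=\Gamma_{n+n_1}$. Acyclicity refers to the group $\Pi_n$ unless we say otherwise.

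By lemma \ref{lem:aniso}(2), the reduction modulo $p$ of the unit ball of $\cC_\lambda(H_n,B)$ is a direct sum of copies of $C_1\otimes\dots\otimes C_r\otimes B^\circ/p$. By proposition \ref{prop:estimate}, an integral cocycle $x$ of positive degree satisfies $p^{\epsilon_r}x=dy+px'$ with $y$ and $x'$ integral. Iterating, and rescaling by elements of $\cO$, shows that $\cC_\lambda(H_n,B)$ is $\frac14$-acyclic.

Lemmas \ref{lem:window}, \ref{lem:tilt} and \ref{lem:aniso}(1), applied to windows of width $1/2$, show that $\cC_\lambda(H_n,B^\flat)$ is $\frac14$-acyclic too. For $t=p^{-j}$, the map $\varphi^{-j}$ is an equivariant bijection from this module onto $\cC_{t\lambda}(H_n,B^\flat)$, and it multiplies valuations by $t$. Using the same three lemmas again, we obtain:
\begin{equation}\label{eq:acyclic}
\cC_{t\lambda}(H_n,\Lambda(B))\text{ is }\tfrac t4\text{-acyclic for all }t\in p^{-\N}.
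\end{equation}

We prove (a). Each window of the module $\cC^0(H_n,B^\flat)$ of continuous functions is the direct limit, as $t\to0$, of the corresponding windows of the $\cC_{t\lambda}(H_n,B^\flat)$. So $\cC^0(H_n,B^\flat)$ is $0$-acyclic. By Shapiro's lemma $B^\flat$, and therefore $B$, is $0$-acyclic for $\Gamma'$. Taking invariants in lemma \ref{lem:tilt} gives $(B^\flat)^{\Gamma'}[u,1]\simeq B^{\Gamma'}[u,1]$ for all $u$. Choose $\varpi\in\cO$ with $0<v(\varpi^p)<1$. As $(B^\flat)^{\Gamma'}$ is perfect, every power bounded element of $B^{\Gamma'}$ is a $p$-th power modulo $\varpi^p$. The uniform ring $B^{\Gamma'}$ is thus perfectoid, and lemma \ref{lem:shrink} applies.

Let $M$ be as in definition \ref{def:good}. Choose linear maps $\iota:M\to\Lambda(B)^k$ and $q:\Lambda(B)^k\to M$ with $q\iota=1$, both losing at most $c_0$, and put $a=2c_0+1$. For large $n$ and all $\sigma\in\Pi_n$, the maps $\sigma\iota\sigma^{-1}-\iota$ and $\sigma q\sigma^{-1}-q$ gain $a$. Writing $\cC(\cdot)$ for $\cC_{t\lambda}(H_n,\cdot)$, we get equivariant maps
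\[\cC(M)[u,a]\to\cC(\Lambda(B))^k[u-c_0,a]\to\cC(\Lambda(B))^k[u-c_0-\tfrac14,a]\to\cC(M)[u-2c_0-\tfrac14,a].\]
The middle one is zero on higher cohomology by \eqref{eq:acyclic}. By lemma \ref{lem:window}, $\cC_{t\lambda}(H_n,M)$ is $(2c_0+\frac14)$-acyclic for all $t\in p^{-\N}$. These modules are cofinal among the $\cC_t(H_n,M)$, so (c) holds.

Finally, let $m\in M^{\Gamma'}$ and $u>0$. Let $f$ be a truncation of the Mahler expansion of the orbit map $o_m$, with $v(f-o_m)>u$. As $o_m$ is invariant we have $v(df)>u$, and so $v_{t\lambda}(df)>u$ for small $t$ by \eqref{eq:concave}. Lemma \ref{lem:window}(1) gives an invariant $f'\in\cC_{t\lambda}(H_n,M)$ with $v_{t\lambda}(f-f')>u-a$. The vector $f'(1)\in M^{\Gamma'}$ is locally analytic for $H$, and $v(f'(1)-m)>u-a$. This proves (b).
\end{proof}

If $\theta$ is injective everywhere, its maximal minors have no common zero, but each of them may vanish somewhere. We remove this difficulty by adding variables.

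\begin{prop}\label{prop:injective}
A framed tower with $r\ge1$ such that $\theta_\xi$ is injective for every $\xi$ is good.
\end{prop}
\begin{proof}
Choose a basis $\ell_1,\dots,\ell_d$ of the dual of $\Lie H$, and view $\theta$ as a $d\times r$ matrix. Its maximal minors generate the unit ideal of $B$, so it has a left inverse. The functions of finite level are dense in $B$. After shrinking, there is therefore an $r\times d$ matrix $\eta$ with entries in $A$ such that $v(\eta\theta-1)>0$.

Let $U'$ be the product of $U$ with the polydisc $\{v(W_i-1)\ge N,\ 1\le i\le d\}$. It is small, with coordinates $(W_1,\dots,W_d,T_1,\dots,T_e)$ in this order. Put
\[u_j=1+\sum_i\eta_{ji}(W_i-1),\qquad\eta'_{ji}=\eta_{ji}W_i/u_j.\]
We choose $N$ so large that the $u_j$ are units and $v(\eta'\theta-1)>0$. Let $Y'$ be obtained from $Y\times_{U_\infty}U'_\infty$ by adjoining $p$-power roots of the $u_j$ and a second system of $p$-power roots of the $W_i$. It is a framed tower, with
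\[H'=H\times\Zp(1)^{d+r},\qquad\Gamma'=\Zp(1)^d\rtimes\Gamma.\]

Consider the $d+r$ linear forms $\ell_{W_i}+p^{-l}\ell_i$ and $\ell_{u_j}$ on $\Lie H'$. By functoriality for $Y'\to Y$ and by lemma \ref{lem:kummer}, their matrix on the Sen map of $Y'$ is
\[\begin{pmatrix}1_d&p^{-l}\theta+\beta\\ \eta'&\beta'\end{pmatrix},\]
where the matrices $\beta$ and $\beta'$ do not depend on $l$. Its first $d$ leading principal minors are equal to $1$. The others are the leading principal minors of
\[\beta'-\eta'\beta-p^{-l}\eta'\theta=-p^{-l}\bigl(\eta'\theta+p^l(\eta'\beta-\beta')\bigr),\]
and they are units for large $l$. So $Y'$ is triangular, hence good by proposition \ref{prop:triangular}.

The projection $Y'\to Y$ has a section, obtained by setting the $W_i$ and all the new roots equal to $1$. This section is equivariant for the inclusion of $\Pi$ in $\Pi'=H'\rtimes\Gamma'$, which is a section of $\Pi'\to\Pi$. Write $Y'=\Spa B'$ and $M'=M\otimes\Lambda(B')$. Then $B^\Gamma$ is a retract of the perfectoid ring $(B')^{\Gamma'}$, so it is perfectoid. In the same way, the modules occurring in (b) and (c) for $M$ are retracts of the corresponding modules for $M'$, compatibly with locally analytic vectors. Hence $Y$ is good.
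\end{proof}

\section{Kedlaya's conjecture over a smooth affinoid}\label{sec:end}

We return to a $G$-torsor $\Xt$ over an arbitrary smooth affinoid $X$.

\begin{lemm}\label{lem:tube}
Assume that the Sen map of $\Xt$ is injective everywhere. There is a good framed tower $Y$, with $H=G\times\Zp(1)^k$ and $\Gamma$ centralizing $G$, and a map $Y\to\Xt$, equivariant for $\Pi\to G$, such that $Y/\Gamma\to\Xt$ has a $G$-equivariant section.
\end{lemm}
\begin{proof}
Embed $X$ in a closed polydisc of dimension $e\ge1$, with ideal $I=(f_1,\dots,f_k)$. As $X$ is smooth, $I/I^2$ is a direct summand of the restriction of the module of differentials. So there is a vector $\delta$ with entries in $I$ such that $f_i+df_i(\delta)\in I^2$ for all $i$. On $U=\{v(f_i)\ge N\}$ with $N$ large, the map $\phi=\mathrm{id}+\delta$ satisfies $v(\delta)\ge v(f)-c$ and $v(f\circ\phi)\ge2v(f)-c$ at every point, for a constant $c$. Its iterates converge to a retraction $\pi:U\to X$. The affinoid $U$ is small, with $T_i=1+px_i$, where the $x_i$ are the coordinates of the polydisc.

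Let $Y$ be obtained from $\pi^*\Xt\times_UU_\infty$ by adjoining the $p$-power roots of the units $1+f_i$. Then $Y/\Gamma$ is $\pi^*\Xt$ with these roots adjoined. Over $X$ we can take all the roots equal to $1$, and this gives the section.

Let $\xi$ be a point of $Y$ above $X$, and let $z\in\fs_\xi$ have trivial component in $\Lie H$. Since its component in $\Lie G$ is trivial, the hypothesis gives $\pi_*z=0$. So $z$ is killed by the Sen map of every tower pulled back from $X$, in particular by those of the cyclotomic tower and of the Kummer towers. By lemma \ref{lem:kummer}, $z$ is a tangent vector which kills $\pi^*\Omega_X$, and it also kills the $df_i$. Hence $z=0$.

The locus where $\theta$ is not injective is closed in the Berkovich spectrum of $B$. Its image in that of $U$ is compact and disjoint from $X$, so it becomes empty if we increase $N$. We conclude by proposition \ref{prop:injective}.
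\end{proof}

\begin{proof}[Proof of theorem \ref{thm:modules}]
Take $Y$ as in lemma \ref{lem:tube}. The diamond $\Xt$ is a retract of $Y/\Gamma=\Spa B^\Gamma$. It is therefore represented by the image $\widetilde A$ of an idempotent endomorphism of $B^\Gamma$, which is a perfectoid ring. Frobenius identifies $\At^{(0,\rho]}$ with $\At^{(0,\rho/p]}$ and multiplies valuations by $p$, so we may assume that $\rho\le1$.

Put $M_B=M\otimes_\Lambda\Lambda(B)$. For an open subgroup $\Gamma'$ of $\Gamma$, the trace to $\Lambda(B)^\Gamma$ followed by the retraction is a continuous, $\Lambda$-linear and $G$-equivariant map $\psi:\Lambda(B)^{\Gamma'}\to\Lambda$. It is surjective by \eqref{eq:trace}, and it induces a surjection $\psi:M_B^{\Gamma'}\to M$. So (1) follows from (b). In particular there is a locally analytic $a\in\Lambda(B)^{\Gamma'}$ with $v(\psi(a)-1)>0$. Dividing by $\psi(a)$, we may assume that $\psi(a)=1$.

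We prove (2). Inflate a class $x\in R^i_\la(M)$ along $\Pi\to G$. It vanishes by (c). Restricting both the group and the functions, we find that $x$ vanishes in $H^i(G'\times\Gamma',\cC_t(G',M_B))$ for some $t$ and some open subgroups $G'$ and $\Gamma'$. By (a) and almost purity, $\cC_t(G',M_B)$ is acyclic with bounded loss for $\Gamma'$. By Hochschild--Serre, $x$ therefore vanishes in $H^i(G',\cC_t(G',M_B^{\Gamma'}))$. After decreasing $G'$ and $t$, the formula
\[f\longmapsto\bigl(g\mapsto\psi(g(a)f(g))\bigr)\]
defines an equivariant retraction of $\cC_t(G',M_B^{\Gamma'})$ onto $\cC_t(G',M)$. Hence $x=0$.

For (3), choose $\iota:M\to\Lambda^k$ and $q:\Lambda^k\to M$ with $q\iota=1$. By (1), applied to the modules of linear maps, we can replace $\iota$ and $q$ by locally analytic maps such that $q\iota$ is close to $1$. Then $(q\iota)^{-1}$ is locally analytic, so we can arrange that $q\iota=1$ again. The idempotent $\iota q$ has entries in $\Lambda^\la$. Its image on $\Lambda^k$ is $M$ and its image on $(\Lambda^\la)^k$ is $M^\la$, which proves (3).
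\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Theorem \ref{thm:modules} gives $(1)\Rightarrow(2)$. Assume (2). Choose units $u_1,\dots,u_k$ on $X$ whose differentials generate $\Omega_X$. Adjoining $\mu_{p^\infty}$ and the $p$-power roots of the $u_i$ gives a torsor under $Q=\Zp(1)^k\rtimes\Gal(K(\mu_{p^\infty})/K)$. Its Sen map $\theta^Q$ is injective by lemma \ref{lem:kummer}. Let $\mathbf L$ be the local system attached to a faithful representation $T$ of $Q$, and let $\Spa B'$ be the pullback of this torsor to $\Xt$.

The module $\Dt^{(0,1]}(\mathbf L)$ generates $T\otimes\At^{(0,1]}(B')$. Apply the continuous map $\sum p^k[x_k]\mapsto\sum p^kx_k^\sharp$. By (2), we find that $T\otimes B'$ is generated by vectors $m$ which are fixed by $Q$ and locally analytic for $G$. The coordinates of such a vector are locally analytic for $G\times Q$. So they are killed at $x$ by $\theta_x(z)+\theta^Q_x(z)$, for every $z\in\cT_x$. If $\theta_x(z)=0$, this says that the endomorphism $\theta_x^Q(z)$ of $T\otimes C$ kills all the $m(x)$. Hence $\theta^Q_x(z)=0$, and $z=0$.
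\end{proof}

\begin{proof}[Proof of corollary \ref{cor:point}]
Take $X=\Spa K$. The space $\cT_x$ is a line, and by Sen's theorem \cite[Thm.~11]{Sen} the Sen map vanishes only if the inertia group of $K_\infty/K$ is finite. So theorems \ref{thm:main} and \ref{thm:modules} apply.

Put $\Lambda=\At^{(0,1]}(\widehat K_\infty)$, and let $m\in\widehat K_\infty^\flat$ be locally analytic. The Teichm\"uller lifts of the Mahler coefficients of its orbit map define some $f\in\cC_t(G',\Lambda)$, and $df=pz$ for a cocycle $z$. Since $R^1_\la(\Lambda)=0$, we have $z=dy$ after decreasing $G'$ and $t$. Then $(f-py)(1)$ is a locally analytic lift of $m$. The locally analytic vectors are dense in $\widehat K_\infty^\flat$, so $(\At_K^\dagger)^\la$ is not contained in $\cO_K$.
\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[AB08]{AB} F.~Andreatta and O.~Brinon, \emph{Surconvergence des repr\'esentations $p$-adiques: le cas relatif}, Ast\'erisque \textbf{319} (2008).

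\bibitem[ALRS26]{ALRS} J.~Ansch\"utz, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo and P.~Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

\bibitem[Ax70]{Ax} J.~Ax, \emph{Zeros of polynomials over local fields: the Galois action}, J. Algebra \textbf{15} (1970).

\bibitem[BCH25]{BCH} R.~Bellovin, H.~Cai and S.~Howe, with an appendix by T.~He, \emph{Characterizing perfectoid covers of abelian varieties}, arXiv:2501.03974.

\bibitem[Ber16]{Ber} L.~Berger, \emph{Multivariable $(\varphi,\Gamma)$-modules and locally analytic vectors}, Duke Math. J. \textbf{165} (2016).

\bibitem[BC08]{BC08} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

\bibitem[BC16]{BC16} L.~Berger and P.~Colmez, \emph{Th\'eorie de Sen et vecteurs localement analytiques}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

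\bibitem[BR25]{BR} L.~Berger and S.~Rozensztajn, \emph{Super-H\"older vectors and the field of norms}, Algebra Number Theory \textbf{19} (2025).

\bibitem[Berk90]{Berk} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[CC98]{CC} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem[DDMS99]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[He22]{He1} T.~He, \emph{Sen operators and Lie algebras arising from Galois representations over $p$-adic varieties}, preprint, 2022.

\bibitem[He24]{He2} T.~He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv:2407.14488.

\bibitem[Ked13]{Ked} K.~S.~Kedlaya, \emph{Frobenius modules over multivariate Robba rings}, arXiv:1311.7468 (numbering as quoted in \cite{Poy}).

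\bibitem[KL15]{KL1} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[KL16]{KL2} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory, II: imperfect period rings}, arXiv:1602.06899.

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Por24]{Por} G.~Porat, \emph{Locally analytic vectors and decompletion in mixed characteristic}, arXiv:2407.19791.

\bibitem[Poy24]{Poy} L.~Poyeton, \emph{Locally analytic vectors and $\mathbf Z_p$-extensions}, arXiv:2412.03272.

\bibitem[QY26]{QY} T.~Qiu and J.~Yu, \emph{On the surjectivity of the geometric Sen map of perfectoid torsors}, arXiv:2609.08287.

\bibitem[RC22]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

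\bibitem[Sch13a]{Sch1} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch13b]{Sch2} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

\bibitem[Sen80]{Sen} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980).

\bibitem[Wei26]{Wei} X.~Wei, \emph{On Berger's conjecture}, arXiv:2612.51034.

\end{thebibliography}

\end{document}
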